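\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\wt}{\operatorname{wt}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{conj}{Rank Conjecture}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{quest}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}

\begin{document}

\begin{abstract}
The rank conjecture predicts that $r\le k$ whenever $(\Z/p)^r$ acts freely on a product of $k$ spheres. We prove it for all primes when the dimensions of the spheres exceed an explicit function of $k$, and for all dimensions when $p$ exceeds an explicit function of $k$. The proofs use symmetric powers of cochains, Adams operations, and a count of lengths in a $\Z/2$-graded cohomology theory.
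\end{abstract}

\title[Free actions on products of spheres]{Free Actions on Products of Spheres in High Dimensions and at Large Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

We prove the rank conjecture for free actions on a product of $k$ spheres whenever either the prime or the smallest dimension is large in terms of $k$ alone.

Fix a prime $p$, and set $G=(\Z/p)^r$ and $\F=\F_p$. Cohomology has coefficients in $\F$ unless others are indicated, and $X_G$ denotes the Borel construction of a $G$-space $X$. We say that $G$ \emph{acts freely on a product of spheres of dimensions} $n_1,\dots,n_k\ge1$ if there is a finite-dimensional free $G$-CW complex homotopy equivalent to $S^{n_1}\times\cdots\times S^{n_k}$. Write $k_o$ for the number of odd $n_i$. Rotating the odd spheres gives such an action with $r=k_o$.

\begin{conj}
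If $(\Z/p)^r$ acts freely on a product of $k$ spheres, then $r\le k$.
\end{conj}

The case $k=1$ is due to Smith \cite{Smi44}, and the case $k=2$ to Conner \cite{Con57} and Heller \cite{Hel59}. Spheres of equal dimension were treated by Carlsson \cite{Car82} and Adem--Browder \cite{AB88}. For $p=2$, the conjecture was recently proved by VandeBogert \cite{Van26}. For odd $p$ and spheres of unequal dimensions, the strongest general results we know of are these:

\begin{introthm}\label{known}
Suppose $G$ acts freely on a product of spheres of dimensions $n_1,\dots,n_k$.
\begin{enumerate}
\item \emph{(Hanke \cite{Han09})} If $p>3(n_1+\cdots+n_k)$, then $r\le k_o$.
\item \emph{(Okutan--Yal\c{c}\i n \cite{OY13})} If the $n_i$ are sufficiently large in terms of $G$, $k$ and the differences $|n_i-n_j|$, then $r\le k$.
\end{enumerate}
\end{introthm}

Our first theorem removes the dimensions from the bound in (1). Set
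$$
p_0(k)=k(k+3)^{k/2}+1.
$$

\begin{introthm}\label{largeprime}
Suppose $G$ acts freely on a product of spheres of dimensions $n_1,\dots,n_k$. Then $r\le k_o$ in each of the following cases:
\begin{enumerate}
\item $p>p_0(k)$;
\item all the $n_i$ are odd, and $p>2^k$;
\item $p>n_1+\cdots+n_k+1$.
\end{enumerate}
\end{introthm}

Our second theorem removes the differences from the bound in Theorem \ref{known}(2), and makes that bound explicit.

\begin{introthm}\label{largedim}
Let $p$ be any prime, and suppose $G$ acts freely on a product of spheres of dimensions $n_1,\dots,n_k$. If
$$
n_i\ge 2(1+p+\cdots+p^k)+3\quad\text{for all } i,
$$
then $r\le k$. In particular, this holds if $n_i>4p^k$ for all $i$.
\end{introthm}

Together they give a statement in which no prime is excluded.

\begin{introcor}\label{maincor}
The Rank Conjecture holds, at every prime, for all products of $k$ spheres whose dimensions exceed $4p_0(k)^k$. For odd spheres it suffices that the dimensions exceed $2^{k^2+2}$.
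\end{introcor}

None of these results assumes that the action on cohomology is trivial. They do fall short of the full conjecture. For a given $k$, the cases not covered here or in \cite{Van26} involve an odd prime $p\le p_0(k)$ and at least one sphere of dimension at most $4p^k$.

Theorem \ref{largedim} comes from a result that is not specific to spheres. For a space $Y$, put
$$
b_N(Y)=\sum_{i\le N}\dim_\F H^i(Y).
$$

\begin{introthm}[cf.\ Theorem \ref{growth}]\label{introgrowth}
Let $X$ be a finite-dimensional free $G$-CW complex with $\dim_\F H^*(X)<\infty$. If $X$ is $\bigl(2\frac{p^r-1}{p-1}+2\bigr)$-connected, then there is an $\epsilon>0$ such that $b_N(\Omega X)\ge\epsilon N^r$ for all $N$.
\end{introthm}

Parts of our arguments resemble the work of Brown--Miller--Thompson--Walker \cite{BMTW17} on matrix factorizations. They obtain power operations from permutation actions on tensor powers, which split because the order of the group is invertible, and they prove a vanishing theorem by comparing weights of Adams operations. Their numerical input is a formula for lengths of $\Z/2$-graded homology in which the dimension of a regular local ring appears as an exponent. Similar features appear here in a different setting, though none of their theorems is needed.

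In Section \ref{symmetric}, permutation actions on $w$-th tensor powers, for $w<p$, provide strictly commutative mod $p$ cochains in a range of weights. Adams operations show that, in this range, nothing obstructs a map from a model of $BG$ to a polynomial ring in $r$ variables. Krull's height theorem then bounds $r$. That last step goes back to Halperin \cite{Hal77}, and the overall plan is the one Hanke carried out with the filtered forms of Cenkl--Porter \cite{CP84}. The new point is that all of $H^*(BG)$ can be placed in weight one, so that the weights need not grow with the dimensions of the spheres.

The proof of Theorem \ref{introgrowth}, in Section \ref{conjecture}, runs as follows. In place of a cyclic power of $X$ we use the free loop space $LX$, with its action of the circle $\T$. Let $Y$ be a product of $r$ lens spaces and a complex projective space, each of dimension proportional to an integer $s$. A general position argument produces a section of a vector bundle on $Y$ whose zero locus maps to $(LX)_{G\times\T}$. This is a geometric and quantitative variant of a theorem of Goodwillie \cite{Goo85}. The Euler class of the bundle is divisible by a large factorial, so it vanishes mod $p$. We therefore use a $\Z/2$-graded cohomology theory built from Drinfeld's ring of level structures, a regular local ring of dimension $r$ in which $p\ne0$. (For earlier uses of such rings in equivariant topology, see \cite{HKR00,BHNNNS19}.) In this theory, the Euler class generates an ideal of length at least $s^{r+1}$, and that length is bounded above by a sum of Betti numbers of $(LX)_{G\times\T}$.

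\section{Symmetric powers of cochains}\label{symmetric}

In this section $p$ is odd and $r\ge1$. Spaces are replaced by their singular simplicial sets, and $BG$ is the nerve of $G$.

\subsection{Construction}

We use the formalism of Cartan \cite{Car76}. Let $N$ be the simplicial cochain complex whose term in simplicial degree $n$ is the normalized cochain complex of $\Delta^n$. For a simplicial set $Y$, the complex $\Hom(Y,N)$ of simplicial maps is the normalized cochain complex of $Y$.

\begin{defn}
A \emph{cochain system} is a simplicial object $\nabla$ in non-negatively graded cochain complexes, with each $\nabla^j_n$ finite-dimensional over $\F$, together with a \emph{unit} $\F\to\nabla$ from the constant object, such that
\begin{enumerate}
\item each simplicial vector space $\nabla^j$ has trivial homotopy groups, and
\item the unit $\F\to\nabla_n$ is a quasi-isomorphism for each $n$.
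\end{enumerate}
\end{defn}

Let $\Sym^wN$ denote the coinvariants of the symmetric group acting on $N^{\otimes w}$, with the usual signs.

\begin{lem}\label{systems}
\begin{enumerate}
\item Tensor products of cochain systems are cochain systems, and $\Sym^wN$ is a cochain system for $1\le w<p$.
\item For a cochain system $\nabla$, there is a natural isomorphism $H^*\Hom(Y,\nabla)\cong H^*(Y)$. Under these isomorphisms, every unit-preserving map $\nabla\otimes\nabla'\to\nabla''$ induces the cup product.
\item If $G$ acts freely on $Y$, then $\Hom(Y,\nabla)$ is a complex of injective $\F G$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
Under the Dold--Kan correspondence, $N^i$ is the complex $\F\xrightarrow{=}\F$ in degrees $i+1$ and $i$. Thus $N$ is a cochain system. The assertion about tensor products follows from the Eilenberg--Zilber and K\"unneth theorems. For $w<p$, averaging exhibits $\Sym^wN$ as a summand of $N^{\otimes w}$ containing the unit. This proves (1).

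An acyclic complex of vector spaces is a sum of two-term acyclic complexes. So $\nabla^j$ is a sum of copies of the $N^i$. This sum is finite in each simplicial degree, and hence is also a product. Part (3) follows, since $\Hom(Y,N^i)$ is the module of functions on a free $G$-set.

Each $N^i$ is an injective simplicial vector space, so a cochain system is an injective resolution of the constant object $\F$. Unit-preserving maps between cochain systems therefore exist and are unique up to homotopy. Comparing with $N$, and with the cup product $N\otimes N\to N$, gives (2).
\end{proof}

A \emph{weighted algebra} is a graded-commutative dg $\F$-algebra $A=\bigoplus_{w\ge0}A(w)$ with a second grading, the \emph{weight}, which is preserved by the differential and has no effect on signs. Define a weighted algebra $\cA(Y)=\cA_r(Y)$ by
$$
\cA(Y)(w)=\Hom\bigl(Y,(\Sym^wN)^{\otimes r}\bigr).
$$
By Lemma \ref{systems}, the cohomology of $\cA(Y)(w)$ is $H^*(Y)$ for $1\le w<p$, and products in this range of weights are cup products. The unit of $N^{\otimes r}$ gives a cocycle $\tau\in\cA(Y)(1)$ representing $1$. For a point we have $\cA(\mathrm{pt})=\F[\tau]$, concentrated in degree zero.

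\subsection{Adams operations}

Let $S=\F[t_1,\dots,t_r]$, with $|t_i|=2$ and zero differential. The proof of the next result is a purity argument, of the kind used for formality with torsion coefficients in \cite{CH22}.

\begin{prop}\label{base}
There are a weighted algebra $R$ with $R(0)=\F$, a map of weighted algebras $R\to\cA(BG)$, and a map of dg algebras $\pi\colon R\to S$ such that, for $1\le w<p$,
\begin{enumerate}
\item $R(w)\to\cA(BG)(w)$ is a quasi-isomorphism, and
\item $\pi$ induces a surjection $H^*(R(w))\to S$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $r=1$, and write $A=\cA_1(B\Z/p)$. Multiplication by $\lambda\in\F^\times$ on $\Z/p$ induces an automorphism $\psi^\lambda$ of $A$. These Adams operations are simultaneously diagonalizable. If $x$ has degree $n$ and $\psi^\lambda x=\lambda^ax$ for all $\lambda$, call
$$
2a-n\in\Z/(2p-2)
$$
the \emph{defect} of $x$. Defects add under multiplication, and the differential lowers the defect by one. The ring $H^*(B\Z/p)$ has a basis consisting of the classes $t^j$, of degree $2j$ and defect $0$, and $st^j$, of degree $2j+1$ and defect $1$.

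We build $R$ as a free graded-commutative algebra with an additional grading $\delta$ by the non-negative integers. The differential will lower $\delta$ by one, and an element with $\delta=e$ will map to an element of defect $e$. The generators of weight one are cocycles $[t^j]$ and $[st^j]$, for $j\ge0$, with $\delta=0$ and $\delta=1$ respectively. They map to eigenvectors representing the indicated classes. The generators of weight $w\ge2$ will satisfy $1\le\delta\le2w-1$.

Let $2\le w<p$, and suppose the subalgebra $R'$ on the generators of weight less than $w$ has been constructed. The map
$$
H^*(R'(w))\to H^*(A(w))
$$
is surjective, as one sees by multiplying the generators of weight one by $[t^0]^{w-1}$. A monomial in $R'(w)$ has at least two factors, so it satisfies
$$
0\le\delta\le2w-2<2p-2.
$$
Thus $\delta$ is determined by its residue modulo $2p-2$, and the kernel of the map above has a basis represented by cocycles $c$ that are homogeneous for both degree and $\delta$. For each such $c$, adjoin a generator $v$ of weight $w$ with $dv=c$ and $\delta(v)=\delta(c)+1$. Send $v$ to a primitive of the image of $c$, chosen in the same eigenspace as that image. This achieves (1) in weight $w$. We stop at $w=p-1$.

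Define $\pi([t^j])=t^j$, and let $\pi$ vanish on all other generators. Then $\pi$ kills every monomial with $\delta>0$. If $v$ is a generator with $\delta(dv)=0$, then $dv$ is a polynomial in the $[t^j]$, and $\pi(dv)$ is the class of its image in $\F[t]\subseteq H^*(B\Z/p)$. That class is zero. Hence $\pi d=0$, and (2) is clear.

For general $r$, let $R_1$ and $\pi_1$ be the objects just constructed, and put $R(w)=R_1(w)^{\otimes r}$ and $\pi=\pi_1^{\otimes r}$. The external products
$$
\cA_1(B\Z/p)(w)^{\otimes r}\to\cA_r(BG)(w)
$$
form a map of weighted algebras. It induces the K\"unneth isomorphism for $1\le w<p$, by Lemma \ref{systems}(2).
\end{proof}

\subsection{Models for Borel constructions}

For $J\subseteq\{1,\dots,k\}$, write $n_J=\sum_{j\in J}n_j$, and similarly for other sequences.

\begin{defn}
A sequence of positive integers $(w_1,\dots,w_k)$ is \emph{admissible} for $(n_1,\dots,n_k)$ if the following hold for all $i$ and $J$:
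\begin{enumerate}
\item if $n_J<n_i$, then $w_J<w_i$;
\item if $n_i$ is even and $n_J<2n_i$, then $w_J<2w_i$.
\end{enumerate}
Its \emph{total weight} is $W=w_1+\cdots+w_k$.
\end{defn}

The sequence $w_i=n_i$ is always admissible. There are also admissible sequences whose size depends only on $k$:

\begin{lem}\label{weights}
There is an admissible sequence with $W\le k(k+3)^{k/2}$. If all the $n_i$ are odd, there is one with $W=2^k-1$.
\end{lem}

\begin{proof}
For the second assertion, arrange that $n_1\le\cdots\le n_k$, and take $w_i=2^{i-1}$.

For the first, consider the polyhedron in $\mathbb R^k$ defined by $w_i\ge1$ and by those inequalities $w_i-w_J\ge1$ and $2w_i-w_J\ge1$ that the definition requires. It contains $(n_1,\dots,n_k)$ and contains no line, so it has a vertex $w$. This vertex solves $Aw=(1,\dots,1)^{\mathsf T}$, where $A$ is an invertible integer matrix formed from $k$ of the inequalities. By Cramer's rule, $|\det A|\,w$ is an integer point of the polyhedron. Up to sign, its entries are determinants of matrices whose rows have squared norm at most $k+3$. Hadamard's inequality bounds each entry by $(k+3)^{k/2}$.
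\end{proof}

\begin{thm}\label{model}
Let $X$ be a $G$-space such that
$$
H^*(X)\cong\bigotimes_{i=1}^k\F[\xi_i]/(\xi_i^2),\qquad|\xi_i|=n_i\ge1,
$$
as graded rings, and assume $G$ acts trivially on $H^*(X)$. Suppose there is an admissible sequence with $W+1<p$. If $H^*(X_G)$ vanishes in high degrees, then $r\le k_o$.
\end{thm}

The proof needs some notation and a lemma. Let $\Lambda$ be the free graded-commutative algebra on the generators below, each of which has a degree, a weight and a \emph{level}:
$$
\begin{array}{l|ccc}
 & \text{degree} & \text{weight} & \text{level}\\ \hline
x_i,\text{ for }1\le i\le k & n_i & w_i & n_i\\
z_i,\text{ for }n_i\text{ even and }2w_i\le W & 2n_i-1 & 2w_i & 2n_i
\end{array}
$$
The degree of a monomial is at most its level. The differential given by $d_0x_i=0$ and $d_0z_i=x_i^2$ preserves weight and level. In weights at most $W$, its cohomology has as a basis the square-free monomials $x_J=\prod_{j\in J}x_j$.

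Put $M=R\otimes\Lambda$, with $R$ as in Proposition \ref{base}. For $1\le n\le\infty$ and $1\le w\le W+1$, let $\Lambda(n,w)$ be the span of the finitely many monomials $m$ of level less than $n$ and weight less than $w$, and set
$$
M(n,w)=\bigoplus_mR(w-\wt m)\otimes m\subseteq M(w),
$$
the sum being over the same monomials. We will extend the differential of $R$ to $M$, and extend $R\to\cA(BG)\to\cA(X_G)$ to a map of weighted algebras $\phi\colon M\to\cA(X_G)$, in such a way that
\begin{equation}\label{conditions}
dx_i\in M(n_i,w_i),\qquad dz_i-x_i^2\in M(2n_i,2w_i),\qquad \phi(x_i)|_X\text{ represents }\xi_i.
\end{equation}

\begin{lem}\label{cone}
Suppose $d$ and $\phi$ have been defined on the generators of level less than $n$ and satisfy \eqref{conditions}. Let $1\le w\le W+1$, and assume that $n_J<n$ implies $w_J<w$. Then $M(n,w)$ is a complex, and the mapping cone $C$ of
$$
\phi\colon M(n,w)\to\cA(X_G)(w)
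$$
has $H^j(C)=0$ for $j<n$. If $n<\infty$, there is an isomorphism $H^n(C)\cong H^n(X)$. It sends the class of a pair $(f,y)$, where $df=0$ and $dy=\phi(f)$, to the class of $y|_X$.
\end{lem}

\begin{proof}
By \eqref{conditions}, for each monomial $m$ the element $dm-d_0m$ involves only monomials of smaller level and smaller weight, and its coefficients in $R$ have positive degree. So $M(n,w)$ is a complex. Ordering the monomials by level, and then by decreasing degree, gives it a finite filtration whose quotients are shifts of the complexes $R(w')$ with $1\le w'<p$.

Replacing $R$ by $\cA(EG)$ in the definition of $M(n,w)$ gives a complex $\widetilde M$ of $\F G$-modules, and $\phi$ extends to an equivariant map
$$
\widetilde\phi\colon\widetilde M\to\cA(EG\times X)(w).
$$
The filtration and Proposition \ref{base}(1) show that $M(n,w)\to\widetilde M^G$ is a quasi-isomorphism. Thus $C$ is quasi-isomorphic to $\widetilde C^G$, where $\widetilde C$ is the cone of $\widetilde\phi$.

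Restriction to a vertex of $EG$ kills the coefficients of positive degree. By the same filtration, it gives a quasi-isomorphism $\widetilde M\to(\Lambda(n,w),d_0)$. So, on cohomology, $\widetilde\phi$ is identified with the map
$$
\Lambda(n,w)\to\cA(X)(w),\qquad m\mapsto\tau^{w-\wt m}\phi(m)|_X.
$$
The assumption on $w$ shows that $H^*(\Lambda(n,w))$ has as a basis all the $x_J$ with $n_J<n$, and $x_J$ maps to $\prod_{j\in J}\xi_j$. Therefore $H^*(\widetilde\phi)$ is the inclusion of $H^{<n}(X)$ into $H^*(X)$. Hence $H^j(\widetilde C)=0$ for $j<n$, and $H^n(\widetilde C)=H^n(X)$ as $G$-modules.

By Lemma \ref{systems}(3), $\widetilde C$ is a bounded below complex of injective $\F G$-modules. It follows that $H^j(\widetilde C^G)=0$ for $j<n$ and $H^n(\widetilde C^G)=H^n(X)^G=H^n(X)$. The isomorphism has the stated form because $\Lambda(n,w)$ is zero in degrees $n$ and higher.
\end{proof}

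\begin{proof}[Proof of Theorem \ref{model}]
We define $d$ and $\phi$ by induction on the level. Admissibility says that Lemma \ref{cone} applies when $(n,w)$ is the level and weight of a generator.

For $x_i$, take $(n,w)=(n_i,w_i)$. Choose a cocycle $(f,y)$ of $C$ corresponding to $\xi_i$, and put $dx_i=f$ and $\phi(x_i)=y$.

For $z_i$, take $(n,w)=(2n_i,2w_i)$. We have $d(x_i^2)=2x_i\,dx_i\in M(n,w)$, and the pair $(d(x_i^2),\phi(x_i)^2)$ is a cocycle of $C$ corresponding to $\xi_i^2=0$. It is therefore a coboundary: there are $g\in M(n,w)$ and $y\in\cA(X_G)(w)$ with
$$
dg=d(x_i^2)\quad\text{and}\quad dy=\phi(x_i)^2-\phi(g).
$$
Put $dz_i=x_i^2-g$ and $\phi(z_i)=y$.

In both cases $d^2=0$ and $\phi d=d\phi$ on the new generator, and \eqref{conditions} holds. Once all the generators have been treated, Lemma \ref{cone} with $(n,w)=(\infty,W+1)$ gives
\begin{equation}\label{computes}
H^*(M(\infty,W+1))\cong H^*(X_G).
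\end{equation}

Let $S'$ be the polynomial ring over $S$ on variables $e_i$ of degree $n_i$, one for each even $n_i$. Extend $\pi$ to a map of graded algebras $M\to S'$ by sending $x_i$ to $e_i$ for even $n_i$, and the odd generators of $\Lambda$ to zero. Define $q_1,\dots,q_k\in S'$ by
$$
q_i=\begin{cases}
\pi(dx_i)&\text{if $n_i$ is odd,}\\
\pi(dz_i)&\text{if $n_i$ is even and $2w_i\le W$,}\\
e_i^2&\text{otherwise,}
\end{cases}
$$
and set $Q=S'/(q_1,\dots,q_k)$. The $q_i$ are homogeneous of positive degree, so Krull's height theorem gives
$$
\dim Q\ge r+(k-k_o)-k=r-k_o.
$$
For even $n_i$ we have $q_i\equiv e_i^2$ modulo $(t_1,\dots,t_r)$, and so $Q$ is a finitely generated $S$-module.

For even $n_i$ we also have $\pi(dx_i)=0$, since $S'$ is evenly graded. Hence $M\to Q$ is a chain map, where $Q$ has zero differential. By Proposition \ref{base}(2), the image of the composition
$$
H^*(R(W+1))\to H^*(M(\infty,W+1))\to Q
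$$
is the image of $S$ in $Q$. By \eqref{computes}, this image vanishes in high degrees. Thus $\dim Q=0$, and $r\le k_o$.
\end{proof}

\section{The Rank Conjecture}\label{conjecture}

Now $p$ is any prime and $r\ge1$. Let $\T\subseteq\C$ be the unit circle, and put $\Gamma=G\times\T$. For a $G$-space $X$, the group $\Gamma$ acts on $LX=\operatorname{Map}(\T,X)$ by $((g,\lambda)\gamma)(\theta)=g\gamma(\lambda\theta)$.

\subsection{Families of loops in general position}

Let $V_j$ be the space of real trigonometric polynomials on $\T$ of degree at most $j$ and mean zero. We let $G$ act trivially and put $(\lambda q)(\theta)=q(\lambda\theta)$ for $\lambda\in\T$. Then
$$
V_j\cong\chi\oplus\chi^2\oplus\cdots\oplus\chi^j,
$$
where $\chi$ is the standard character of $\T$.

Write $G^{*m}$ for the $m$-fold join of $G$. Its points are formal sums $\sum_{i=1}^ms_ig_i$ with $g_i\in G$, $s_i\ge0$ and $\sum s_i=1$. It is a free $G$-complex and is $(m-2)$-connected. Let $\T$ act on $S^{2l-1}\subseteq\C^l$ by scalars.

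\begin{prop}\label{position}
Let $X$ be a $c$-connected $G$-space, where $c\ge0$, and let $m,l,j$ be positive integers such that
$$
m+2l-2<(j+1)(c+1).
$$
Put $K=G^{*m}\times S^{2l-1}$. There are a $\Gamma$-invariant open set $U\subseteq K$, a $\Gamma$-map $U\to LX$, and a $\Gamma$-map $q\colon K\to V_j$ such that $q^{-1}(0)\subseteq U$.
\end{prop}

\begin{proof}
Since $X$ is $c$-connected, there is a $G$-map $\sigma$ to $X$ from the $(c+1)$-skeleton of $G^{*m}$. This skeleton consists of the points with at most $c+2$ non-zero coordinates $s_i$.

Choose real polynomials $f_1,\dots,f_m$ of degree at most $j$ on $\C^l=\mathbb R^{2l}$ whose coefficients, taken all together, are algebraically independent over $\Q$. Taking them close to the constant $1$, we may assume they are positive on $S^{2l-1}$. For $x=(\sum s_ig_i,z)\in K$, put $h_i(x)=s_if_i(z)$. Let $\mu(x)$ be the $(c+3)$-rd largest of these $m$ numbers, counted with multiplicity, or $0$ if $m<c+3$. The set
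$$
Z=\{x\in K\mid\mu(x)=\textstyle\max_ih_i(x)\}
$$
is closed and $G$-invariant. For $x\notin Z$, rescale the numbers $\max(h_i(x)-\mu(x),0)$ to numbers $s_i'$ with sum $1$. At most $c+2$ of them are non-zero, and $s_i'=0$ whenever $s_i=0$. So $\sigma'(x)=\sigma(\sum s_i'g_i)$ defines a $G$-map $K\setminus Z\to X$.

Put $B(x)=\{\theta\in\T\mid\theta x\in Z\}$ and $U=\{x\in K\mid B(x)=\emptyset\}$. Then $U$ is open and $\Gamma$-invariant, and sending $x$ to the loop $\theta\mapsto\sigma'(\theta x)$ defines a $\Gamma$-map $U\to LX$.

We claim that $B(x)$ always has at most $j$ elements. Suppose it contains distinct points $\theta_0,\dots,\theta_j$. For each $a$, there are $c+3$ indices $i$ for which the numbers $s_if_i(\theta_az)$ are equal and positive. This gives $(j+1)(c+2)$ homogeneous linear equations in the coefficients of $f_1,\dots,f_m$. The equations are linearly independent, because the $s_i$ involved are non-zero and a polynomial of degree at most $j$ can take arbitrary values at $j+1$ distinct points. They are defined over the field generated by the $s_i$ and the real coordinates of $z,\theta_0,\dots,\theta_j$. That field has transcendence degree at most $(m-1)+(2l-1)+(j+1)$. Since the coefficients of the $f_i$ are algebraically independent, we get
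$$
(j+1)(c+2)\le(m-1)+(2l-1)+(j+1),
$$
contrary to the hypothesis. The claim follows.

For $x\in K$, the function $\varphi(\theta)=\prod_{b\in B(x)}|\theta-b|^2$ is therefore a trigonometric polynomial of degree at most $j$. Its mean $\varphi_0$ is positive, so $\varphi_0-\varphi$ is an element of $V_j$ that is positive on $B(x)$. Because $Z$ is closed and $\T$ is compact, the same element is positive on $B(x')$ for all $x'$ near $x$. A partition of unity now gives a continuous map $q\colon K\to V_j$ with $q(x)$ positive on $B(x)$ for every $x$. This condition is convex, and it is $\Gamma$-invariant because $B((g,\lambda)x)=\lambda^{-1}B(x)$. Averaging over $\Gamma$, we may assume $q$ is equivariant. If $q(x)=0$, then $B(x)$ is empty.
\end{proof}

\subsection{A $\Z/2$-graded cohomology theory}

Let $\kappa$ be an algebraic closure of $\F$, and let $E$ be the Morava $E$-theory of a formal group of height $r$ over $\kappa$. By the Goerss--Hopkins--Miller theorem \cite{GH04}, $E$ is a commutative ring spectrum. It is even and $2$-periodic, with
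$$
E_0=W(\kappa)[[u_1,\dots,u_{r-1}]],
$$
and its formal group law $F$ is the universal deformation. Write $[a](x)$ for the $a$-series of $F$. All lengths below are lengths of $E_0$-modules. We need the following description of the ring of level-$p$ structures on $F$.

\begin{thm}[{Drinfeld \cite[Proposition 4.3]{Dri74}; see also \cite{Str97}}]\label{drinfeld}
There is a finite $E_0$-algebra $D$ that is a regular local ring of dimension $r$ with residue field $\kappa$, and a regular system of parameters $t_1,\dots,t_r$ of $D$, such that $[p](x)$ is a unit multiple, in $D[[x]]$, of
$$
\prod_{a\in\{0,\dots,p-1\}^r}\Bigl(x-\bigl([a_1](t_1)+_F\cdots+_F[a_r](t_r)\bigr)\Bigr).
$$
\end{thm}

In particular, $[p](t_i)=0$ in $D$. Comparing coefficients of $x$ shows that the initial form of $p$ in $\operatorname{gr}D=\kappa[t_1,\dots,t_r]$ is a product of $p^r-1$ non-zero linear forms. Let $t_1^{d_1}\cdots t_r^{d_r}$ be its leading monomial in the lexicographic order, so that
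\begin{equation}\label{order}
d_1+\cdots+d_r=p^r-1.
\end{equation}

\begin{lem}\label{length}
Let $v\ge0$ and $s\ge1$, and put $a_i=vd_i+s$ and $\bar D=D/(t_1^{a_1},\dots,t_r^{a_r})$. Then $p^v\bar D$ has length at least $s^r$.
\end{lem}

\begin{proof}
The associated graded ring of $\bar D$ is $\kappa[t_1,\dots,t_r]/(t_1^{a_1},\dots,t_r^{a_r})$. For $0\le\alpha_i<s$, the elements $p^v\prod t_i^{\alpha_i}$ have initial forms with leading monomials $\prod t_i^{vd_i+\alpha_i}$. These monomials are distinct and non-zero in the associated graded ring, so the initial forms are linearly independent.
\end{proof}

Embed $G$ in $\T^r$ as the $p$-torsion subgroup. For a space $Y$, write $E^Y$ for the spectrum of maps from $Y_+$ to $E$. Then $P=E^{B\T^r}$ is an even commutative ring spectrum with $P_0=E_0[[t_1,\dots,t_r]]$, where $t_i$ is the Euler class of the $i$-th coordinate character $\chi_i$. The map $P_0\to D$ sending $t_i$ to $t_i$ is a surjection of regular local rings. Its kernel is therefore generated by elements $\eta_1,\dots,\eta_r$ that, together with $t_1,\dots,t_r$, form a regular system of parameters of $P_0$.

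For $x\in P_0$, let $P/x$ be the cone of multiplication by $x$ on $P$, and write $P/(x_1,\dots,x_n)$ for the tensor product over $P$ of the $P/x_i$. Put $\cD=P/(\eta_1,\dots,\eta_r)$. For a space $Y$ over $B\T^r$, define
$$
h^*(Y)=\pi_{-*}(E^Y\otimes_P\cD).
$$
Since $\cD$ is a finite $P$-module, this is a $2$-periodic cohomology theory on spaces over $B\T^r$. It is a module over $E^*(-)$, and the map $P\to\cD$ gives a natural map $E^0(Y)\to h^0(Y)$. We have $E\simeq P/(t_1,\dots,t_r)$ as $P$-modules, so $h^0(\mathrm{pt})=\kappa$ and $h^1(\mathrm{pt})=0$.

\begin{lem}\label{upper}
Let $Y'\to Y$ be a map of spaces over $B\T^r$, where $Y'$ is a CW complex of dimension at most $N$. The image of $h^0(Y)\to h^0(Y')$ has length at most $b_N(Y)$.
\end{lem}

\begin{proof}
We may assume $Y$ is a CW complex. Let $F^i$ be the kernel of restriction from $h^0(Y)$ to the $(i-1)$-skeleton. By cellular approximation, $F^{N+1}$ maps to zero in $h^0(Y')$. The Atiyah--Hirzebruch spectral sequence exhibits $F^i/F^{i+1}$ as a subquotient of $H^i(Y;h^{-i}(\mathrm{pt}))$. The coefficients are constant because $B\T^r$ is simply connected, and they are $\kappa$ or $0$.
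\end{proof}

Let $u\in E^0(B\T)$ be the Euler class of $\chi$. For every space $Y$ over $B\Gamma$, we get a map $P_0[u]\to E^0(Y)\to h^0(Y)$. For a free action of $\Gamma$ on a manifold, we identify the orbit space with the Borel construction.

\begin{lem}\label{lower}
Let $a_1,\dots,a_r,l\ge1$, let $\Gamma\subseteq\T^{r+1}$ act coordinatewise on
$$
\widetilde Y=S^{2a_1-1}\times\cdots\times S^{2a_r-1}\times S^{2l-1},
$$
and put $Y=\widetilde Y/\Gamma$ and $\bar D=D/(t_1^{a_1},\dots,t_r^{a_r})$. The map $P_0[u]\to h^0(Y)$ induces an injection
$$
\bar D[u]/(u^l)\hookrightarrow h^0(Y).
$$
\end{lem}

\begin{proof}
We have $Y=L\times\C P^{l-1}$, where $L$ is a product of lens spaces, and $h^0(Y)=h^0(L)[u]/(u^l)$. So it suffices to show that $P_0\to h^0(L)$ induces an injection of $\bar D$.

Up to homotopy, $L$ is the fiber product over $B\T^r$ of the sphere bundles of the representations $\chi_i^{\oplus a_i}$ and $\chi_i^p$, for $1\le i\le r$. The Gysin cofiber sequences give
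$$
E^L\otimes_P\cD\simeq\bar\cD\otimes_PP/\bigl([p](t_1),\dots,[p](t_r)\bigr),
\qquad
\bar\cD=P/(\eta_1,\dots,\eta_r,t_1^{a_1},\dots,t_r^{a_r}),
$$
compatibly with the maps from $P$. The sequence defining $\bar\cD$ is regular, so $\pi_0\bar\cD=\bar D$.

If $x\in P_0$ is a non-zero-divisor, then $\pi_1(P/x)=0$. Homotopy classes of $P$-linear endomorphisms of $P/x$ therefore inject into $\pi_0(P/x)$, and multiplication by $x$ on $P/x$ is null. It follows that every element of $\ker(P_0\to\bar D)$ acts by a null map on $\bar\cD$. This applies to each $[p](t_i)$. Hence $\bar\cD\to E^L\otimes_P\cD$ is the inclusion of a summand.
\end{proof}

\subsection{Growth of the cohomology of loop spaces}

\begin{thm}\label{growth}
Put $\rho=\frac{p^r-1}{p-1}$ and $C=2(r+1)(2\rho+3)$. If $X$ is a $(2\rho+2)$-connected $G$-space, then
$$
b_{Cs}\bigl((LX)_G\bigr)\ge s^r/C\quad\text{for all integers } s\ge1.
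$$
\end{thm}

\begin{proof}
Set $c=2\rho+2$ and $j=2(r+1)s$, so that $j(c+1)=Cs$. Let $p^v$ be the largest power of $p$ dividing $j!$, and put
$$
a_i=vd_i+s,\qquad l=j+s,\qquad m=2(a_1+\cdots+a_r).
$$
Since $v\le j/(p-1)$, equation \eqref{order} gives
\begin{equation}\label{size}
m+2l\le(2j\rho+2rs)+(2j+2s)=j(c+1).
\end{equation}

Let $\widetilde Y$, $Y$ and $\bar D$ be as in Lemma \ref{lower}. By \eqref{size}, $Y$ is a closed manifold of dimension at most $Cs$. The free $G$-manifold $\prod S^{2a_i-1}$ has dimension at most $m-1$, so it admits a $G$-map to $G^{*m}$. Thus there is a $\Gamma$-map $\widetilde Y\to G^{*m}\times S^{2l-1}$. Proposition \ref{position} applies by \eqref{size}, and we pull back its conclusion along this map. We obtain a section of the vector bundle $\widetilde Y\times_\Gamma V_j$ on $Y$, together with an open neighborhood of its zero locus that maps to $(LX)_\Gamma$ over $B\Gamma$.

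Triangulate $Y$. Let $Y_0$ be the union of the closed simplices that meet the zero locus, and let $Y_1$ be the union of the other closed simplices. If the triangulation is fine enough, $Y_0$ lies in the neighborhood above. The map $P_0[u]\to h^0(Y_0)$ then factors through $h^0((LX)_\Gamma)$. If $I$ denotes its kernel, Lemma \ref{upper} gives
\begin{equation}\label{bound}
\operatorname{length}(P_0[u]/I)\le b_{Cs}\bigl((LX)_\Gamma\bigr).
\end{equation}

The Euler class of our bundle is
$$
e=[1](u)\,[2](u)\cdots[j](u)\equiv j!\,u^j\pmod{u^{j+1}}.
$$
The section has no zeros on $Y_1$, so $e$ lifts to $E^0(Y,Y_1)$. For $\alpha\in I$, the image of $\alpha$ in $h^0(Y)$ lifts to $h^0(Y,Y_0)$. Since $Y=Y_0\cup Y_1$, we conclude that $e\alpha=0$ in $h^0(Y)$. By Lemma \ref{lower}, the ideal $(e)$ of $\bar D[u]/(u^l)$ is therefore a quotient of $P_0[u]/I$.

Filter this ideal by powers of $u$. For each of the $s$ integers $i$ with $j\le i<l$, the $i$-th quotient contains $j!\,\bar Du^i=p^v\bar Du^i$. By Lemma \ref{length}, the ideal has length at least $s^{r+1}$. Combining this with \eqref{bound} and the Serre spectral sequence of the fibration $(LX)_G\to(LX)_\Gamma\to B\T$, we get
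$$
s^{r+1}\le b_{Cs}\bigl((LX)_\Gamma\bigr)\le b_{Cs}(B\T)\,b_{Cs}\bigl((LX)_G\bigr)\le Cs\cdot b_{Cs}\bigl((LX)_G\bigr).
$$
Dividing by $Cs$ gives the result.
\end{proof}

\subsection{Proofs of the main theorems}

If $X$ is a finite-dimensional free $G$-CW complex with $\dim_\F H^*(X)<\infty$, then $H^*(X_G)$ is finite-dimensional. Indeed, it is finite in each degree by the Serre spectral sequence, and it is bounded because $X_G\simeq X/G$.

\begin{proof}[Proof of Theorem \ref{introgrowth}]
Evaluation at $1\in\T$ gives a fibration $\Omega X\to(LX)_G\to X_G$. Since $X$ is simply connected, each $H^i(\Omega X)$ is finite-dimensional, and $\pi_1(X_G)=G$ is a $p$-group. So $H^i(\Omega X)$ has a finite filtration whose quotients are trivial local systems on $X_G$. The Serre spectral sequence then gives
$$
b_N\bigl((LX)_G\bigr)\le\dim_\F H^*(X_G)\cdot b_N(\Omega X).
$$
The result follows from Theorem \ref{growth}, as $b_N(\Omega X)$ is positive and non-decreasing in $N$.
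\end{proof}

\begin{proof}[Proof of Theorem \ref{largedim}]
Let $X$ be the given free $G$-complex. If $r>k$, we may pass to a subgroup and assume $r=k+1$. Then $\frac{p^r-1}{p-1}=1+p+\cdots+p^k$, and the hypothesis on the $n_i$ says that $X$ has the connectivity required in Theorem \ref{introgrowth}. Hence $b_N(\Omega X)\ge\epsilon N^{k+1}$. But $\Omega X$ has Poincar\'e series $\prod_i(1-z^{n_i-1})^{-1}$, so $b_N(\Omega X)\le(N+1)^k$. This is a contradiction. The last assertion holds because $1+p+\cdots+p^k\le2p^k-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{largeprime}]
In each case there is an admissible sequence with $W+1<p$: use Lemma \ref{weights} in cases (1) and (2), and $w_i=n_i$ in case (3). Since $W\ge k$, the prime $p$ is odd and $p>k+1$.

By Theorem \ref{model}, it suffices to check that $G$ acts trivially on the cohomology of the given complex $X$. Let $I$ be the ideal of elements of positive degree in $H^*(X;\Z)$. Then $I/I^2\cong\Z^k$, and $GL_k(\Z)$ has no element of order $p$ because $p-1>k$. So $G$ acts trivially on $I/I^2$, and hence on every $I^j/I^{j+1}$. A unipotent automorphism of finite order of a torsion-free abelian group is the identity. Thus $G$ acts trivially on $H^*(X;\Z)$, and so also on $H^*(X)=H^*(X;\Z)/p$.
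\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Apply Theorem \ref{largeprime} if $p>p_0(k)$, and Theorem \ref{largedim} otherwise. For odd spheres, argue in the same way with $2^k$ in place of $p_0(k)$.
\end{proof}

The connectivity hypothesis in Theorem \ref{introgrowth} cannot simply be dropped:

\begin{ex}
The compact Lie group $G_2$ is $2$-connected and contains $(\Z/2)^3$ \cite{BS53}, which acts freely by translation. By Bott's theorem \cite{Bot56}, the homology of $\Omega G_2$ is torsion-free, with Poincar\'e series $(1-z^2)^{-1}(1-z^{10})^{-1}$. So $b_N(\Omega G_2)$ grows only quadratically.
\end{ex}

We know of no such example at an odd prime. A positive answer to the next question would give the Rank Conjecture at odd primes for all simply connected products of spheres.

\begin{quest}
For odd $p$, does Theorem \ref{introgrowth} hold when $X$ is only assumed to be simply connected?
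\end{quest}

\end{document}
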